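# Singularities of Theta Divisors on the Moduli Spaces of $G$–Bundles

Claude

*Autonomous unpublished manuscript*

## Introduction

Fix a complex algebraic group $G$, simple and simply connected, with dual Coxeter number $h$, and a smooth connected projective complex curve $C$ of genus $g\ge 2$. Write $\mathfrak M$ for the moduli space of semistable $G$-bundles on $C$. Kumar and Narasimhan [KN] proved that $\operatorname{Pic}\mathfrak M\simeq\mathbb Z$ and that $\mathfrak M$ is Gorenstein with anticanonical bundle of level $2h$. Thus $\mathfrak M$ is a Fano variety. So is the moduli space $\mathfrak N$ of $G$-bundles with Borel structures at $m\geq1$ points of $C$, taken with the anticanonical weights (cf. §1.2).

Whether such spaces are K-stable is a question about the singularities of their theta divisors. For vector bundles it is Problem 9(1) of Xu and Zhuang [XZ]. In rank two and odd degree it was answered by Keller for a general curve and by Cheltsov and Ross for every curve (see [CR, §1]). Our results hold for every $G$, every $C$ and every choice of marked points. The first one bounds the singularities of a single divisor.

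**(A) Theorem.** *If $D$ is an effective Cartier divisor of level $k>0$ on $\mathfrak M$, then $(\mathfrak M,\frac1kD)$ is log canonical. Tian's invariants satisfy $\alpha(\mathfrak M)=\frac1{2h}$ and $\alpha(\mathfrak N)\geq\frac12$.*

This is a non-abelian analogue of the theorem of Kollár and Ein–Lazarsfeld on pluri-theta divisors [EL].

By the criterion of Fujita and Li, a Fano variety is K-semistable if and only if $S(F)\le A(F)$ for all prime divisors $F$ over it (cf. §1.4). On $\mathfrak N$, Theorem (A) gives this inequality up to a factor $2$. Our main result removes that factor on the dense open set of *very stable* bundles, those with no non-zero nilpotent Higgs field (cf. §1.3).

**(B) Theorem.** *We have $S(F)\le A(F)$ for every prime divisor $F$ over $\mathfrak N$ whose centre contains a very stable point. That is, the local stability threshold of $\mathfrak N$ is at least $1$ at every very stable point.*

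Theorem (2.3) is more precise. It applies at every regularly stable point, with an error term governed by the dimension of the cone of nilpotent Higgs fields.

These results do not settle the K-stability problem. We do not prove $S\le A$ for divisors centred outside the very stable locus, and Theorem (B) needs at least one marked point.

The proofs go through characteristic $p$. The $\mathbb P^1$-fibrations of the affine flag variety show that a section of $\omega^{(1-p)/2}$ is determined by its class modulo the Frobenius power of the maximal ideal of any one point. The leading exponents of sections therefore lie in a cube. Next, $(1-p)/2\equiv\frac12 \pmod p$, so the quantized Hitchin Hamiltonians of Beilinson and Drinfeld act on these sections. At a very stable point they force the set of leading exponents to be almost a lower set of the cube. A correlation inequality then gives the constant in Theorem (B).

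The idea of using Hitchin's symbols, in the absence of nilpotent Higgs fields, to differentiate theta functions arbitrarily often at a bounded cost in level is due to Cheltsov and Ross [CR, §3]. They use the heat operators in rank two. The first step is an affine counterpart of the theorem of Andersen and Haboush on the Frobenius direct image of the Steinberg line bundle [An], [Ha].

## 1. Notation

**(1.1) The stacks.** Fix a Borel subgroup $B\subset G$ and distinct points $x_1,\dots,x_m\in C$, with $m\ge1$. Let $\ell$ be the rank of $G$ and $\rho$ the half sum of the positive roots. Let $\mathrm{Bun}$ be the stack of $G$-bundles on $C$, and $\mathfrak B$ the stack of $G$-bundles with a reduction to $B$ at each $x_j$. Both are smooth and irreducible, and
$$n:=\dim\mathfrak B=(g-1)\dim G+m\dim G/B .$$
We write $\omega$ for the canonical bundle of $\mathfrak B$.

The Iwahori subgroup of the loop group at $x_1$ lies in $\ell+1$ minimal parahoric subgroups $P_0,\dots,P_\ell$, of which $P_1,\dots,P_\ell$ lie in $G[[t]]$. Enlarging the Iwahori subgroup to $P_i$ gives a morphism
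$$\pi_i:\mathfrak B\longrightarrow\mathfrak B_i\qquad(0\le i\le\ell)$$
to a smooth stack of parahoric torsors. It is a $\mathbb P^1$-bundle, locally trivial in the smooth topology (cf. [He]). Hence $\omega^{-1}$ has degree $2$ on the fibres of every $\pi_i$.

A line bundle coming from $\mathrm{Bun}$ has degree $0$ on the fibres of $\pi_1,\dots,\pi_\ell$. Its degree on the fibres of $\pi_0$ is its *level*. Line bundles on $\mathfrak M$, and their sections, extend to $\mathrm{Bun}$. The bundle $\omega_{\mathfrak M}^{-1}$ corresponds to $\omega_{\mathrm{Bun}}^{-1}$ and has level $2h$ ([KNR], [KN, Theorems 2.4 and 2.8]).

The stacks and the maps $\pi_i$ are defined for the split form of $G$ and a smooth pointed curve over any base. The stacks are then smooth over the base, with geometrically irreducible fibres [DS], [He].

**(1.2) The variety $\mathfrak N$.** The bundle $\omega^{-1}$ has level $2h$ and weight $2\rho$ at each $x_j$. It corresponds to the parabolic weight $\rho/h$, which lies in the open alcove. Let $\mathfrak N$ be the moduli space of semistable parabolic bundles with these weights. We recall the following from [TW], [BS] and [Te, §9].

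The variety $\mathfrak N$ is normal and projective of dimension $n$. Like $\mathfrak M$, it is locally the quotient of a smooth affine chart of the stack by a reductive group. For some $r>0$ the bundle $\omega^{-r}$ descends to an ample line bundle $H$ on $\mathfrak N$, and
$$V_k:=H^0(\mathfrak N,H^{k/r})=H^0(\mathfrak B,\omega^{-k})\qquad\text{for } k>0,\ r\mid k .$$
Put $N_k=\dim V_k$.

Let $U\subset\mathfrak N$ be the open set of *regularly stable* points, that is, stable parabolic bundles whose automorphism group is the centre of $G$. It is smooth. The corresponding open substack $\mathfrak U\subset\mathfrak B$ is a gerbe over $U$ with finite band, so $H|_U=\omega_U^{-r}$.

The complement of $U$ has codimension at least $2$. Indeed, a polystable object outside $U$ has a non-central semisimple automorphism. It therefore reduces to a proper connected reductive subgroup $L$ of maximal rank. Put $\dim G-\dim L=2e$, so that $\dim Z(L)\le e$. The objects reducing to $L$ form a subset of codimension at least $(2g-2+m)e-\dim Z(L)\ge2$.

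Consequently $H=\mathcal O(-rK_{\mathfrak N})$. The singularities of $\mathfrak N$ are klt by [Z], so $\mathfrak N$ is a Fano variety.

**(1.3) Nilpotent Higgs fields.** Let $x\in U$ have underlying $G$-bundle $E$. The cotangent space $T^*_xU$ consists of the Higgs fields
$$\phi\in H^0\big(C,\operatorname{ad}E\otimes K_C(x_1+\dots+x_m)\big)$$
whose residue at each $x_j$ lies in the nilradical of the given Borel subalgebra. Set
$$d(x)=\dim\{\phi\in T_x^*U:\phi\text{ is nilpotent}\}.$$
By a *very stable point* we mean a point $x\in U$ with $d(x)=0$. The nilpotent Higgs fields form a closed cone of dimension $n$ in $T^*U$ [BKV]. So the very stable points form a dense open subset of $\mathfrak N$.

**(1.4) Invariants of a divisor.** Let $F$ be a prime divisor on a resolution $\mu:Y\to\mathfrak N$. Its *centre* is $\mu(F)$. We put
$$A(F)=1+\operatorname{ord}_F(K_Y-\mu^*K_{\mathfrak N}),\qquad
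S(F)=\lim_{k\to\infty,\ r\mid k}\ \frac1{kN_k}\sum_{\lambda\ge1}\dim\{s\in V_k:\operatorname{ord}_Fs\ge\lambda\}.$$
The limit exists by [BJ]. The variety $\mathfrak N$ is K-semistable if and only if $S(F)\le A(F)$ for all $F$ [Fu], [Li]. The *local stability threshold* $\delta_x(\mathfrak N)$ is the infimum of $A(F)/S(F)$ over all $F$ whose centre contains $x$.

Suppose that the centre of $F$ contains $x\in U$. Let $t_1,\dots,t_n$ be local coordinates at $x$, put $\partial_i=\partial/\partial t_i$, and let $u$ be a uniformizer of $\mathcal O_{Y,F}$. We define $w(F)$ as the least integer $w\geq0$ such that each derivation $u^w\partial_i$ preserves both $\mathcal O_{Y,F}$ and its maximal ideal. Then
$$\operatorname{ord}_F(\partial_if)\ \ge\ \operatorname{ord}_F(f)-w(F)$$
for every rational function $f$. For the ordinary blow-up of a subvariety of codimension $c$ meeting $U$, one has $A(F)=c$ and $w(F)=1$.

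For a Fano variety $X$, the invariant $\alpha(X)$ is the supremum of the numbers $c$ such that $(X,cD)$ is log canonical for every effective $\mathbb Q$-divisor $D\sim_{\mathbb Q}-K_X$.

In characteristic $p$, the ideal generated by the $p$-th powers of the elements of an ideal $\mathfrak m$ is denoted $\mathfrak m^{[p]}$.

## 2. Statement of the Main Theorems

Both theorems rest on the following proposition, which is proved in §3.

**(2.1) Proposition.** *Let $\kappa$ be an algebraically closed field of characteristic $p>0$, and let $\mathfrak B_\kappa$ be the stack of §1.1 for a pointed curve over $\kappa$. Let $\mathcal L$ be a line bundle on $\mathfrak B_\kappa$ of degree at most $p-1$ on the fibres of each $\pi_i$, and let $s$ be a non-zero section of $\mathcal L$. Then for every smooth chart $Z\to\mathfrak B_\kappa$ and every closed point $z\in Z$,*
$$s\notin\mathfrak m_z^{[p]}\mathcal L .$$

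In §3 we also deduce the following statement in characteristic zero.

**(2.2) Theorem.** *Let $\mathcal L$ be a positive power of $\omega^{-1}$, or of the pull-back to $\mathfrak B$ of $\omega_{\mathrm{Bun}}^{-1}$. Let $e$ be the largest of its degrees on the fibres of the $\pi_i$. If $s$ is a non-zero section of $\mathcal L$, then $(Z,\frac1e\operatorname{div}s)$ is log canonical for every smooth chart $Z\to\mathfrak B$.*

*Proof of Theorem (A), assuming (2.2).* We use the descent of the klt property along pure morphisms, in the following special case ([Z, §2]; see also [TY]). Let $q:Z\to X$ be the quotient of a smooth affine variety by a reductive group. Suppose that $K_X$ is $\mathbb Q$-Cartier and that $\Delta$ is an effective $\mathbb Q$-Cartier $\mathbb Q$-divisor on $X$. If $(Z,q^*\Delta)$ is klt, then so is $(X,\Delta)$.

Let $D$ be an effective Cartier divisor of level $k$ on $\mathfrak M$. Then $2hD$ is the divisor of a section of $\omega_{\mathfrak M}^{-k}$. The map $\mathfrak B\to\mathrm{Bun}$ is smooth and surjective. So by (2.2), the pull-back of $cD$ to any chart of the semistable locus of $\mathrm{Bun}$ is klt for rational $c<1/k$. By descent $(\mathfrak M,cD)$ is klt for these $c$. Hence $(\mathfrak M,\frac1kD)$ is log canonical, and $\alpha(\mathfrak M)\ge\frac1{2h}$. The same argument, applied to the powers of $\omega^{-1}$, gives $\alpha(\mathfrak N)\ge\frac12$.

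It remains to bound $\alpha(\mathfrak M)$ from above. If $G=SL(2)$ and $g=2$, then $\mathfrak M=\mathbb P^3$ and $\alpha=\frac14$. In all other cases the regularly stable locus of $\mathfrak M$ has complement of codimension at least $2$ (cf. [KN, proof of Theorem 2.8]). The stack $\mathrm{Bun}$ carries a line bundle of level one with a non-zero section $\theta$ [LS], [So]. Some power $\theta^k$ descends to $\mathfrak M$. Its divisor there is non-zero, has level $k$, and has all its multiplicities divisible by $k$. Thus $\alpha(\mathfrak M)\le\frac1{2h}$. $\square$

The next theorem is our main result. Theorem (B) is the case $d(x)=0$.

**(2.3) Theorem.** *Let $F$ be a prime divisor over $\mathfrak N$ whose centre contains a point $x\in U$. Then*
$$S(F)\ \le\ A(F)+d(x)\,w(F).$$

The proof is given in §4.

**(2.4) Corollary.** *We have $\delta_x(\mathfrak N)\ge1$ at every very stable point $x$, and $\delta_x(\mathfrak N)\geq\frac{n+1}{2n}$ at every point. The centre of any divisor destabilizing $\mathfrak N$ is disjoint from the very stable locus.*

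*Proof.* The first and last assertions follow from (2.3). The second follows from Theorem (A) and the inequality $\delta\ge\frac{n+1}{n}\alpha$ of [BJ, Theorem A]. $\square$

## 3. Sections Modulo Frobenius Powers – Proofs of (2.1) and (2.2)

**(3.1)** *Proof of Proposition (2.1).* For a section $s$ of a line bundle on a smooth $\kappa$-variety $Z$, let $\Sigma(s)$ be the set of closed points $z$ at which $s$ vanishes modulo $\mathfrak m_z^{[p]}$.

Let $f:Z'\to Z$ be smooth, with $f(z')=z$. Local coordinates at $z$ extend to local coordinates at $z'$, so the map
$$\mathcal O_z/\mathfrak m_z^{[p]}\longrightarrow\mathcal O_{z'}/\mathfrak m_{z'}^{[p]}$$
is injective. Hence $\Sigma(f^*s)=f^{-1}\Sigma(s)$. The section $s$ of the proposition therefore defines a set $\Sigma$ of isomorphism classes in $\mathfrak B(\kappa)$. We must show that $\Sigma$ is empty.

*Step 1. For each $i$, the set $\Sigma$ is a union of fibres of $\pi_i$.*

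Over a small affine chart $Z$ of $\mathfrak B_i$, the map $\pi_i$ becomes the projection $Z\times\mathbb P^1\to Z$, and $\mathcal L$ becomes $\mathcal O(e)$. Here $0\le e\le p-1$, because $s\ne0$. So
$$s\in\mathcal O(Z)\otimes_\kappa H^0(\mathbb P^1,\mathcal O(e)).$$
Let $W\subset\mathcal O(Z)$ be the span of the coefficients of $s$ with respect to a basis of the second factor. It does not depend on the basis.

Take a point $(z,a)$, and choose an affine coordinate $u$ on $\mathbb P^1$ vanishing at $a$. Then $s=\sum_{j=0}^es_ju^j$, and the $s_j$ span $W$. Since $e<p$, the section lies in $(\mathfrak m_z^{[p]},u^p)$ if and only if $W\subset\mathfrak m_z^{[p]}$. This condition does not involve $a$.

*Step 2. Any two points of $\mathfrak B(\kappa)$ are joined by a chain of fibres of the $\pi_i$.*

Put $C^\circ=C\setminus\{x_1\}$. Every $G$-bundle is trivial on $C^\circ$ [DS]. The evaluation map
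$$G(\mathcal O(C^\circ))\longrightarrow\prod_{j=2}^mG(\kappa)$$
is surjective. Indeed, $G(\kappa)$ is generated by root subgroups, and for a root subgroup this is the Chinese remainder theorem. So the trivialization can be chosen to make the reductions at $x_2,\dots,x_m$ standard.

Gluing with the formal disc at $x_1$ now gives a surjection from $G(\kappa((t)))$ onto the set of isomorphism classes in $\mathfrak B(\kappa)$. The image of a coset $\gamma P_i$ is a fibre of $\pi_i$. As $G$ is simply connected, the subgroups $P_0,\dots,P_\ell$ generate $G(\kappa((t)))$ [IM]. This proves Step 2.

By the two steps, $\Sigma$ is either empty or everything. The non-zero section $s$ is non-vanishing at some point, and that point is not in $\Sigma$. $\square$

The next lemma is the usual link between Frobenius powers and discrepancies (cf. [HW]). We include the proof.

**(3.2) Lemma.** *Let $\mu:Y\to Z$ be a birational morphism of smooth varieties over $\kappa$. Let $F\subset Y$ be a prime divisor, let $x\in\mu(F)$ be a closed point, and put $A=1+\operatorname{ord}_FK_{Y/Z}$. If $f\in\mathcal O_{Z,x}$ and $f\notin\mathfrak m_x^{[p]}$, then*
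$$\operatorname{ord}_Ff\le(p-1)A .$$

*Proof.* Choose local coordinates $t_i$ at $x$, and let $dt$ be the exterior product of the $dt_i$. After multiplying $f$ by a monomial, we may assume that the Taylor coefficient $c$ of $\prod_it_i^{p-1}$ in $f$ is non-zero.

Let $\mathcal C$ be the Cartier operator on rational forms of top degree. It satisfies $\mathcal C(a^p\eta)=a\,\mathcal C(\eta)$, and it preserves regular forms on any smooth model. Write $\mathcal C(f\,dt)=f_1\,dt$. Then $f_1$ is regular at $x$ and $f_1(x)^p=c$. So $f_1$ is a unit at $x$, and $f_1\,dt$ has order exactly $A-1$ along $F$.

Suppose that $\operatorname{ord}_Ff\ge(p-1)A+1$. Then $f\,dt$ has order at least $pA$ along $F$. Hence $\mathcal C(f\,dt)$ has order at least $A$ along $F$, a contradiction. $\square$

The stack $\mathfrak B$ is not quasi-compact, so some care is needed in reducing sections modulo $p$. Let $R\subset\mathbb C$ be a finitely generated smooth $\mathbb Z$-algebra over which the pointed curve has a smooth model. Let $\mathfrak B_R$ be the corresponding stack.

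**(3.3) Lemma.** *Let $\mathfrak V\subset\mathfrak B_R$ be an open substack meeting every fibre over $\operatorname{Spec}R$. Let $\mathcal L$ be a line bundle on $\mathfrak B_R$, and let $s\in H^0(\mathfrak V,\mathcal L)$. If $s_{\mathbb C}$ extends to $\mathfrak B$, then $s$ extends to $\mathfrak B_R$.*

*Proof.* The stack $\mathfrak B_R$ is regular, so it suffices to show that $s$ has no pole along a prime divisor. There is no pole along a divisor dominating $\operatorname{Spec}R$, since such a pole would persist over $\mathbb C$. The fibres of $\mathfrak B_R$ are irreducible, so every other prime divisor is the closure of the fibre over a prime of height one. Such a divisor meets $\mathfrak V$. $\square$

**(3.4)** *Proof of Theorem (2.2).* We may take $Z$ affine and connected. Let $F$ be a smooth prime divisor on a smooth birational model $\mu:Y\to Z$, with log discrepancy $A$. Choose a point of $F$, and let $x$ be its image. We must show that $\operatorname{ord}_Fs\le eA$.

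The image of $Z$ is a quasi-compact open substack of $\mathfrak B$. Choose $R$ so that this substack, the restriction of $s$ to it, the chart $Z$, the map $\mu$, the divisor $F$ and the point are all defined over $R$. After localizing $R$, we may assume the following in every geometric fibre:

- $Z$, $Y$ and $F$ are smooth and irreducible, and $\mu$ is birational;
- $s\neq0$;
- the numbers $A$ and $\operatorname{ord}_Fs$ are the same as over $\mathbb C$.

The bundle $\mathcal L$ is defined on $\mathfrak B_R$, and its degrees on the fibres of the $\pi_i$ are constant. By (3.3), $s$ extends to $\mathfrak B_R$.

For each large prime $p$, take a geometric point $R\to\kappa$ of characteristic $p$, and put $j=\lfloor(p-1)/e\rfloor$. Proposition (2.1) applies to $s_\kappa^{\,j}$. So Lemma (3.2) gives
$$j\cdot\operatorname{ord}_Fs\le(p-1)A .$$
Letting $p\to\infty$, we obtain $\operatorname{ord}_Fs\le eA$. $\square$

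## 4. Differential Operators – Proof of Theorem (2.3)

Fix $F$ and $x$ as in Theorem (2.3), and write $A=A(F)$, $w=w(F)$ and $d=d(x)$.

**(4.1) The quantized Hitchin system.** A *differential operator on $\omega_U^{1/2}$* is given, in each system of local coordinates, by an expression $\sum a_\beta\partial^\beta$. Under a change of coordinates with Jacobian $J$, the expressions are related by conjugation with $J^{1/2}$. This conjugation is the substitution $\partial_i\mapsto\partial_i+\frac12\,\partial_iJ/J$, so no square root of $\omega_U$ has to be chosen.

We use the following theorem of Beilinson and Drinfeld [BD, §§2–3], which rests on the theorem of Feigin and Frenkel [FF]. For level structures see also [Fr, §9] and [Zh].

*Let $y\in C\setminus\{x_1,\dots,x_m\}$ be a point with a local coordinate. Let $P$ be a homogeneous invariant polynomial of degree $e>0$ on $\operatorname{Lie}G$, and let $j\ge0$. Then the function on $T^*U$ sending $\phi$ to the $j$-th Taylor coefficient of $P(\phi)$ at $y$ is the symbol in degree $e$ of a global differential operator of order at most $e$ on $\omega_U^{1/2}$.*

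We recall why the marked points cause no difficulty. Add a trivialization of the bundle on the formal disc at $y$. The loop algebra at $y$ acts on the resulting space, and it acts on the pull-back of $\omega^{1/2}$ at the critical level $-h$. The line bundles attached to the flags at the $x_j$ do not change this level. Each $G[[t]]$-invariant vector of the critical vacuum module therefore defines a global operator on $\omega^{1/2}$ over $\mathfrak B$. By [FF], the symbols of these vectors include all the Taylor coefficients above. The operators descend along the étale gerbe $\mathfrak U\to U$.

The common zeros of these symbols in $T_x^*U$ are exactly the nilpotent Higgs fields. So we can choose finitely many operators $Z_1,\dots,Z_q$, of positive orders, whose symbols $z_1,\dots,z_q$ at $x$ cut out this $d$-dimensional cone.

Choose local coordinates $t_1,\dots,t_n$ at $x$, and let $\xi_i$ be the symbol of $\partial_i$ at $x$. After a linear change of coordinates, the nilpotent cone meets $\{\xi_1=\dots=\xi_d=0\}$ only at the origin. Hence there is an integer $b$ such that
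$$\text{every monomial of degree } b+1 \text{ lies in the ideal } (z_1,\dots,z_q,\xi_1,\dots,\xi_d)\subset\mathbb C[\xi]. \tag{1}$$

We also need some operators of order one. The tangent sheaf of $\mathfrak N$ is coherent and $H$ is ample. So, after replacing $r$ by a multiple, we can choose
$$\sigma\in V_r\ \text{ with }\sigma(x)\ne0,\qquad \eta_i\in H^0(U,T_U\otimes H)\ \text{ with }(\eta_i/\sigma)(x)=\partial_i\quad(1\le i\le n).$$
Near $x$ we identify $s\in V_k$ with the function $s/\sigma^{k/r}$. This identification preserves $\operatorname{ord}_F$, since the centre of $F$ contains $x$.

**(4.2) Reduction modulo $p$.** Realize $F$ as a smooth divisor on a projective resolution $\mu:Y\to\mathfrak N$, and choose a point of $F$ above $x$. Take a ring $R\ni\frac12$ as in §3 over which the following are defined:

- $\mathfrak N$, $H$, $U$, the étale gerbe $\mathfrak U\to U$ and the isomorphism $H|_U\simeq\omega_U^{-r}$;
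- $Y$, $\mu$, $F$ and the chosen points;
- the $t_i$, $\sigma$, the $\eta_i$, the $Z_j$, and the finitely many identities expressing (1).

After localizing $R$, we may assume that $\mathfrak N_R$ and $Y_R$ are flat and projective, and that in every geometric fibre:

- $\mathfrak N_\kappa$ is normal and irreducible, and $U_\kappa$ is smooth with complement of codimension at least $2$;
- $Y_\kappa$ and $F_\kappa$ are smooth and irreducible, and $\mu$ is birational;
- the log discrepancy of $F_\kappa$ is $A$, and $\operatorname{ord}_F(\partial_if)\ge\operatorname{ord}_Ff-w$ for all $f$.

The last inequality can be arranged because the $u^w\partial_i$ are regular vector fields tangent to $F$ on an open set meeting $F$.

Put
$$V_{k,\kappa}=H^0(\mathfrak N_\kappa,H^{k/r})=H^0(U_\kappa,\omega^{-k}).$$
By Serre vanishing over $R$, there is a $k_0$, independent of $\kappa$, such that for $k\ge k_0$ this space equals $H^0(\mathfrak N_R,H^{k/r})\otimes_R\kappa$ and has dimension $N_k$. By §1.2 and Lemma (3.3), all its elements then extend to sections of $\omega^{-k}$ on $\mathfrak B_\kappa$.

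Let $V_k^{\ge\lambda}$ and $V_{k,\kappa}^{\ge\lambda}$ be the subspaces defined by $\operatorname{ord}_F\ge\lambda$. Semicontinuity for the line bundles $\mu^*H^{k/r}(-\lambda F)$ on $Y_R$ gives
$$\dim V_k^{\ge\lambda}\le\dim V_{k,\kappa}^{\ge\lambda}\qquad\text{for all }k,\lambda . \tag{2}$$

There are infinitely many primes $p\equiv1\pmod{2r}$, and all but finitely many of them are residue characteristics of $R$. Take a large such $p$ and a geometric point $R\to\kappa$ of characteristic $p$. Set
$$k'=\frac{p-1}2,\qquad k=k'-2rb .$$
Both are multiples of $r$, and we may assume $k\ge k_0$. Note that $k'-k$ does not depend on $p$.

**(4.3) Lemma.** *Let $\beta\in\mathbb N^n$ satisfy $\beta_1=\dots=\beta_d=0$. Then there is a linear map $D_\beta:V_{k,\kappa}\to V_{k',\kappa}$ which is given near $x$ by an expression*
$$\sum_{|\gamma|\le|\beta|}a_\gamma\partial^\gamma\quad(a_\gamma\in\mathcal O_x),\qquad\text{where}\quad\sum_{|\gamma|=|\beta|}a_\gamma(x)\,\xi^\gamma\equiv\xi^\beta\pmod{\xi_1,\dots,\xi_d}.$$

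*Proof.* In $\kappa$ we have $-k'=\frac12$. Conjugation with $J^{-k'}$ is thus the substitution described in (4.1). So the local expressions of $Z_j$ glue to an operator on the line bundle $\omega^{-k'}$ over $U_\kappa$. Hence each $Z_j$ is an endomorphism of $V_{k',\kappa}$. Passing to the trivialization by $\sigma$ conjugates $Z_j$ by a unit, which does not change its symbol.

For a section $s$ of $H^l$ on $U_\kappa$, the expression $\sigma\,ds-l\,s\,d\sigma$ is a regular section of $\Omega^1\otimes H^{l+1}$. Put
$$E_i(s)=\langle\eta_i,\ \sigma\,ds-l\,s\,d\sigma\rangle\in H^0(U_\kappa,H^{l+2}).$$
Near $x$, in the trivialization by $\sigma$, the operator $E_i$ is the vector field $\eta_i/\sigma$.

It follows that for $\nu\in\mathbb N^q$ and $|\gamma|\le b$, the operator
$$Z_1^{\nu_1}\cdots Z_q^{\nu_q}\circ\sigma^{2(b-|\gamma|)}\circ E_1^{\gamma_1}\cdots E_n^{\gamma_n}$$
maps $V_{k,\kappa}$ to $V_{k',\kappa}$ and has symbol $z^\nu\xi^\gamma$ at $x$.

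By (1) and induction on the degree, $\xi^\beta$ is congruent modulo $(\xi_1,\dots,\xi_d)$ to a $\kappa$-linear combination of products $z^\nu\xi^\gamma$ of total degree $|\beta|$ with $|\gamma|\le b$. Let $D_\beta$ be the same combination of the corresponding operators. $\square$

**(4.4) Leading exponents.** Let
$$Q=\mathcal O_x/\mathfrak m_x^{[p]}=\kappa[t_1,\dots,t_n]/(t_1^p,\dots,t_n^p).$$
The derivations $\partial_i$ act on $Q$. Its monomials are indexed by the cube $\Pi=\{0,\dots,p-1\}^n$. We write $\Pi=\Pi'\times\Pi''$ and $\alpha=(\alpha',\alpha'')$, where $\alpha'$ consists of the first $d$ coordinates. The notation $\beta\le\alpha$ refers to the coordinatewise order.

Define a total order on $\mathbb Z^n$ as follows. Smaller $|\alpha|=\sum\alpha_i$ comes first. Among exponents with the same $|\alpha|$, larger $|\alpha'|$ comes first. Remaining ties are broken lexicographically. This order is invariant under translation.

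For $f\in\mathcal O_x\setminus\mathfrak m_x^{[p]}$, let $\operatorname{in}(f)\in\Pi$ be the first exponent occurring in the image of $f$ in $Q$. Then
$$\operatorname{in}(f_1f_2)=\operatorname{in}(f_1)+\operatorname{in}(f_2)\quad\text{if the right side lies in }\Pi, \tag{3}$$
$$\operatorname{in}(\partial^\beta f)=\operatorname{in}(f)-\beta\quad\text{if }0\le\beta\le\operatorname{in}(f). \tag{4}$$
For (4), observe that for $\alpha\in\Pi$ the element $\partial^\beta t^\alpha$ is a non-zero multiple of $t^{\alpha-\beta}$ if $\beta\le\alpha$, and is zero otherwise.

The bundle $\omega^{-k}$ has degree $2k\le p-1$ on the fibres of the $\pi_i$. So by Proposition (2.1), *the map $V_{k,\kappa}\to Q$ is injective*. Define
$$\Delta=\{\operatorname{in}(s):0\ne s\in V_{k,\kappa}\},\qquad
\overline\Delta=\{(\alpha',\gamma''):(\alpha',\alpha'')\in\Delta,\ 0\le\gamma''\le\alpha''\}.$$

**(4.5) Lemma.** *The set $\overline\Delta$ has at most $N_{k'}$ elements.*

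*Proof.* Let $s\in V_{k,\kappa}$ have $\operatorname{in}(s)=\alpha$, and let $\beta=(0,\beta'')$ with $0\le\beta\le\alpha$. We claim that $\operatorname{in}(D_\beta s)=\alpha-\beta$.

By Lemma (4.3), the operator $D_\beta-\partial^\beta$ acts on $Q$ as a sum of terms of two kinds.

A term of the first kind has order less than $|\beta|$, or has order $|\beta|$ and a coefficient vanishing at $x$. Applied to $s$, it produces only monomials of degree greater than $|\alpha|-|\beta|$.

A term of the second kind is a constant multiple of $\partial^\gamma$ with $|\gamma|=|\beta|$ and $|\gamma'|\ge1$. The monomials of $s$ of degree $|\alpha|$ have degree at most $|\alpha'|$ in $t_1,\dots,t_d$. So every monomial of $\partial^\gamma s$ either has degree greater than $|\alpha|-|\beta|$, or has that degree and has degree less than $|\alpha'|$ in $t_1,\dots,t_d$.

In both cases all the exponents produced come strictly after $\alpha-\beta$. The claim now follows from (4).

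Thus every element of $\overline\Delta$ is the leading exponent of an element of $V_{k',\kappa}$. Elements with distinct leading exponents are linearly independent, and the lemma follows. $\square$

**(4.6) Definition.** For $\alpha\in\Pi$ put
$$\varphi(\alpha)=\max\{\operatorname{ord}_Ff:\ f\in\mathcal O_x\setminus\mathfrak m_x^{[p]},\ \operatorname{in}(f)=\alpha\}.$$
By Lemma (3.2), by (3) and by (4) respectively, we have
$$0\le\varphi\le(p-1)A, \tag{5}$$
$$\varphi(\alpha)+\varphi(\beta)\le\varphi(\alpha+\beta)\quad\text{if }\alpha,\beta,\alpha+\beta\in\Pi, \tag{6}$$
$$\varphi(\alpha',\alpha'')\le\varphi(0,\alpha'')+|\alpha'|\,w. \tag{7}$$
To obtain (7), apply $\partial^{(\alpha',0)}$ to a function attaining $\varphi(\alpha)$. By (5) and (6), $\varphi$ is non-decreasing for the coordinatewise order.

**(4.7) Lemma.** *The mean value of $\varphi$ on $\overline\Delta$ is at most $k'(A+dw)$.*

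*Proof.* We use Harris's inequality [Hr]: on a finite product of finite totally ordered sets, with the uniform probability measure, any two non-decreasing functions satisfy
$$\mathbb E(f_1f_2)\ge\mathbb E(f_1)\,\mathbb E(f_2).$$
For one factor this is Chebyshev's sum inequality. The general case follows by averaging over one factor at a time.

Fix $\alpha'\in\Pi'$ such that the slice $\Lambda=\{\alpha'':(\alpha',\alpha'')\in\overline\Delta\}$ is non-empty. By construction $\Lambda$ is a lower set of $\Pi''$. Apply Harris's inequality to $\varphi(\alpha',\cdot)$ and the indicator function of $\Pi''\setminus\Lambda$. It shows that the mean of $\varphi(\alpha',\cdot)$ on $\Lambda$ is at most its mean on $\Pi''$.

Let $\tau=(p-1,\dots,p-1)\in\Pi''$. By (7), (6) and (5), for every $\alpha''\in\Pi''$,
$$\begin{aligned}
\varphi(\alpha',\alpha'')+\varphi(\alpha',\tau-\alpha'')&\le\varphi(\alpha',\alpha'')+\varphi(0,\tau-\alpha'')+|\alpha'|\,w\\
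&\le\varphi(\alpha',\tau)+d(p-1)w\\
&\le(p-1)(A+dw).
\end{aligned}$$
The map $\alpha''\mapsto\tau-\alpha''$ is a bijection of $\Pi''$. So the mean of $\varphi(\alpha',\cdot)$ on $\Pi''$ is at most $\frac{p-1}2(A+dw)$. This holds for every slice, which proves the lemma. $\square$

**(4.8)** *Proof of Theorem (2.3).* Since $V_{k,\kappa}$ injects into $Q$, the dimension of any subspace of $V_{k,\kappa}$ equals the number of leading exponents of its non-zero elements. Hence
$$\dim V_{k,\kappa}^{\ge\lambda}\le\#\{\alpha\in\Delta:\varphi(\alpha)\ge\lambda\}.$$
Sum over $\lambda\geq1$. Using (2), the inequality $\varphi\ge0$, and Lemmas (4.5) and (4.7), we get
$$\sum_{\lambda\ge1}\dim V_k^{\ge\lambda}\ \le\ \sum_{\alpha\in\Delta}\varphi(\alpha)\ \le\ \sum_{\alpha\in\overline\Delta}\varphi(\alpha)\ \le\ k'N_{k'}\,(A+dw).$$
The two outer terms are defined over $\mathbb C$. Divide by $kN_k$, and let $p\to\infty$ through the primes of (4.2). The difference $k'-k$ is fixed, and $N_k$ is a polynomial in $k$ for large $k$ divisible by $r$. So $k'N_{k'}/kN_k\to1$, and we obtain $S(F)\le A+dw$. $\square$

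**(4.9) Remark.** The marked points are needed for Proposition (2.1). The operators of (4.1) also exist on $\mathrm{Bun}$. But $\omega_{\mathrm{Bun}}^{(1-p)/2}$ has level $h(p-1)$, and it has sections divisible by the $p$-th power of a theta function of level one. The injectivity in (4.4) therefore fails along the divisor of that function.

**(4.10) Question.** Can the term $d(x)\,w(F)$ be removed from Theorem (2.3), and does the resulting inequality also hold for centres outside $U$? This would prove that $\mathfrak N$ is K-semistable for every $G$ and every pointed curve of genus at least $2$.
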